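# An endpoint estimate for centered maximal operators in high dimensions

Claude

*Autonomous unpublished manuscript*

## Abstract

We prove that the centered Hardy–Littlewood maximal operator over Euclidean balls satisfies

$$|\{x\in\mathbb R^n:\mathcal Mf(x)>\lambda\}|\le C\sqrt{\log n}\;\lambda^{-1}\|f\|_{L^1}$$

with an absolute constant $C$. The best earlier bound was of order $\sqrt n\log n$. We also prove that on a noncompact symmetric space of real rank one and dimension $n$ the same inequality holds with the constant $C\log n$, and with a constant independent of $n$ if only balls of radius at least $1$ are used.

## 1. Introduction

A basic fact of real-variable theory, on $X=\mathbb R^n$ as well as on a symmetric space $X$ of noncompact type, is that the centered maximal operator

$$\mathcal Mf(x)=\sup_{r>0}\frac1{|B(x,r)|}\int_{B(x,r)}|f(z)|\,dz$$

satisfies the endpoint estimate

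$$|\{x\in X:\mathcal Mf(x)>\lambda\}|\le c(X)\,\lambda^{-1}\|f\|_{L^1(X)}.\tag{1.1}$$

We write $c(X)$ for the best constant in (1.1). On symmetric spaces, where balls are not doubling, (1.1) is due to Strömberg [16]. It is essential there that the balls be centered: Ionescu [6] showed that in real rank one the endpoint estimate for the noncentered operator is from $L^{2,1}$ to $L^{2,\infty}$.

The Vitali covering lemma gives $c(\mathbb R^n)\le3^n$. Stein and Strömberg [15] proved that $c(\mathbb R^n)\le Cn$ and asked whether $c(\mathbb R^n)$ is bounded, as the $L^p$ norms of $\mathcal M$ are for $p>1$. Stein returned to this question in [14]. For cubes the answer is negative (Aldaz [1]), and the constant grows at least like $n^{1/4}$ (Iakovlev and Strömberg [5]). For balls the linear bound was improved only recently, by Spector and Stockdale [11], who showed that $c(\mathbb R^n)\le C\sqrt n\log n$. They bound the heat maximal operator by $C\log n$ and lose a factor $\sqrt n$ in comparing balls with Gaussians, a loss which that comparison cannot avoid. Our first theorem removes the power of $n$.

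THEOREM A. *There is an absolute constant $C$ such that for all $n\ge2$*

$$c(\mathbb R^n)\le C\sqrt{\log n}.$$

The heat maximal operator is dominated pointwise by $\mathcal M$, so Theorem A also improves the bound of [11] for that operator from $\log n$ to $\sqrt{\log n}$.

For real hyperbolic spaces of dimension $n$, the best bound known to us is $Cn\log n$, due to Li and Lohoué [7]. Let $\mathcal M_{\mathcal R}$ denote the maximal operator with radii restricted to a set $\mathcal R$, and normalize the metric of a rank one space so that its largest sectional curvature is $-1$. We will prove the following:

THEOREM B. *There is an absolute constant $C$ such that, if $X$ is a noncompact symmetric space of real rank one and dimension $n$, then*

$$c(X)\le C\log n\qquad\text{and}\qquad\|\mathcal M_{[1,\infty)}\|_{L^1(X)\to L^{1,\infty}(X)}\le C.$$

We do not compare balls with the heat kernel. Ball averages solve the Euler–Poisson–Darboux equation, which is a damped wave equation when the logarithm of the volume is taken as time. After smoothing over a bounded interval of this time, the solution satisfies a nonlinear energy inequality whose right-hand side is $C\|f\|_{L^1}$. Summing over about $\log n$ scales gives the bound $C\log n$. To gain the square root we use the fact that, in $\mathbb R^n$, the fourth roots of the smoothed averages are nearly convex functions of the center.

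Several ingredients have earlier sources. The use of a concave function of the solution comes from the theory of equations with $L^1$ data [2], and our multiplier is a weighted form of the usual one for damped waves [8]. The passage from an energy bound to a maximal inequality is a dyadic relative of an argument on parabolic capacity [10]. That an $L^2$ estimate at a fixed height loses only the number of scales is already the mechanism in [11]. Semiconvexity was used by Eldan and Lee [4] to improve weak type estimates for the Ornstein–Uhlenbeck semigroup, and Section 4 is related to the principle that a concentrated maximum is nearly attained at many places [3].

The paper is organized as follows. In Section 2 we introduce the smoothed averages and prove the energy inequality. In Section 3 we prove Theorem B, together with the bound $c(\mathbb R^n)\le C\log n$. Section 4 contains a maximal inequality for semiconvex functions, proved in four steps. Theorem A is deduced from it in Section 5.

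We end this section with what is not proved here. We do not decide whether $c(\mathbb R^n)$ is bounded. Our method also says nothing in higher rank, where ball averages are not functions of the Laplacian.

## 2. Preliminaries

Throughout, $X$ is either $\mathbb R^n$ or a noncompact symmetric space of real rank one and dimension $n$. The letters $C,c$ denote positive absolute constants. We may assume that $n$ exceeds a large absolute constant, since this excludes only finitely many spaces, for which (1.1) is known. We put $N=\log_2n$ and write $\|\cdot\|$ for the norm of $L^2(X)$. Let $\Lambda=-\Delta$ and $P_s=e^{-s\Lambda}$.

The area of a sphere of radius $r$ is $A(r)=c_nr^{n-1}$ in $\mathbb R^n$. In rank one it is $A(r)=c_n(\sinh r)^{n-1}(\cosh r)^m$, where $m\in\{0,1,3,7\}$. Let $v(r)=\int_0^rA$ be the volume of the ball, and let $\gamma=A/v$.

LEMMA 1. *One has $-\gamma^2/n\le\gamma'\le0$. In rank one, moreover, $(n-1)\coth r\le\gamma(r)\le2n\coth r$, and $(n-1)\|\phi\|\le2\|\nabla\phi\|$ for all $\phi\in H^1(X)$.*

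*Proof of Lemma* 1. The function $h=A'/A$ equals $(n-1)/r$ or $(n-1)\coth r+m\tanh r$. In both cases $-h^2/(n-1)\le h'\le0$, so that $A\le(A/h)'\le\frac n{n-1}A$. Integration gives $h\le\gamma\le\frac n{n-1}h$. Since $\gamma'=\gamma(h-\gamma)$, the assertions about $\gamma$ follow. In rank one $\Delta r=h\ge n-1$, whence $(n-1)\int\phi^2\le\int\phi^2\Delta r\le2\|\phi\|\|\nabla\phi\|$. □

We parametrize the radius $r$ in two ways:

$$\tau=\log v(r),\qquad t=\int_0^r\frac{d\rho}{\gamma(\rho)}.$$

Then $dt=\varepsilon\,d\tau$, where $\varepsilon=\varepsilon(\tau)=\gamma(r)^{-2}$. Put $\ell=\log\varepsilon$. Lemma 1 gives

$$0\le\ell'(\tau)\le2/n.\tag{2.1}$$

In $\mathbb R^n$ one has $t=r^2/2n$ and $\varepsilon=2t/n$. In rank one, $t\approx r^2/n$ and $\varepsilon\approx t/n$ as long as $t\le C/n$. We call an interval $\mathcal I$ of values of $\tau$ *admissible* if $\sup_{\mathcal I}\varepsilon\le n^{10}\inf_{\mathcal I}\varepsilon$. A dot denotes differentiation in $\tau$.

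Let $\psi(\eta)=(10\pi\cosh(\eta/10))^{-1}$. This is a probability density with $|\psi'|\le\psi/10$, $|\psi''|\le\psi/100$ and $|(\log\psi)''|\le1/100$. Define

$$k(\rho,\tau)=\frac{\psi(\eta)}{v(\rho)},\qquad\eta=\log v(\rho)-\tau.$$

It suffices to prove our theorems for nonnegative, nonzero $f\in C_c^\infty(X)$. Fix such an $f$ and put

$$u(x,\tau)=f*k=\int_Xf(z)\,k(d(x,z),\tau)\,dz.$$

The kernel has integral $1$. Its first two derivatives are integrable because $n$ is large, and this justifies the differentiations and integrations by parts below. The function $u$ is smooth and positive, and

$$\|u(\cdot,\tau)\|_{L^1}=\|f\|_{L^1},\qquad|\dot u|\le\frac u{10},\qquad\frac1{v(r)}\int_{B(x,r)}f\le Cu(x,\tau).\tag{2.2}$$

The last inequality holds because the kernel of the ball average is $e^\eta1_{\{\eta\le0\}}/v(\rho)$.

LEMMA 2. *There are a vector field $E$ and a function $\tilde u\ge0$ such that*

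$$\ddot u+\dot u=\operatorname{div}(\varepsilon\nabla u+E),\tag{2.3}$$

$$|E|\le\sqrt\varepsilon\,\tilde u,\qquad|\operatorname{div}E|\le\tilde u,\qquad\sqrt\varepsilon\,|\nabla u|\le2u+\tilde u.\tag{2.4}$$

*For $j=2,4$, every $\tau$ and every admissible interval $\mathcal I$,*

$$\int_X\frac{\tilde u^j}{u^{j-1}}\,dx\le Cn^{-j}\|f\|_{L^1},\qquad\int_{\mathcal I}\int_X\frac{\tilde u^j}{u^{j-1}}\,dx\,d\tau\le C\|f\|_{L^1}.\tag{2.5}$$

*Proof of Lemma* 2. Let $\kappa=k+\dot k=(\psi-\psi')/v$. Then $0<\kappa\le2k$, $|\dot\kappa|\le k$, and $\partial_\rho k=-\gamma(\rho)\kappa$. Hence

$$\operatorname{div}\big(\gamma(\rho)^{-2}\nabla k\big)=-A^{-1}\partial_\rho(v\kappa)=\frac{\psi''-\psi'}v=\dot\kappa.$$

Since $\gamma(\rho)^{-2}=\varepsilon(\tau+\eta)$, equation (2.3) holds if $E$ is the convolution of $f$ with

$$E_0=a\,\gamma(\rho)^{-2}\nabla k,\qquad a=1-\frac{\varepsilon(\tau)}{\varepsilon(\tau+\eta)}.$$

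We have

$$|E_0|=|a|\sqrt{\varepsilon(\tau+\eta)}\,\kappa,\qquad\operatorname{div}E_0=a\dot\kappa-(1-a)\ell'(\tau+\eta)\kappa,\qquad|\nabla k|=\frac{\kappa}{\sqrt{\varepsilon(\tau+\eta)}}.$$

In view of (2.1), the inequalities (2.4) hold with $\tilde u=f*(qk)$, where

$$q(\tau,\eta)=2e^{3|\eta|/n}\big(|\ell(\tau+\eta)-\ell(\tau)|+\ell'(\tau+\eta)\big).$$

Hölder's inequality gives $\tilde u^j\le u^{j-1}\,f*(q^jk)$, so

$$\int_X\tilde u^ju^{1-j}\,dx\le\|f\|_{L^1}\int q^j\psi\,d\eta.$$

By (2.1), $q\le Cn^{-1}(1+|\eta|)e^{3|\eta|/n}$, which proves the first part of (2.5). On an admissible interval $\int_{\mathcal I}\ell'(\tau+\sigma)\,d\tau\le C(N+|\sigma|)$, and therefore

$$\int_{\mathcal I}q\,d\tau\le C(1+|\eta|)(N+|\eta|)e^{3|\eta|/n}.$$

The two bounds on $q$ give $\int_{\mathcal I}\int q^j\psi\,d\eta\,d\tau\le CN/n$, which proves the second part. □

From now on we work with

$$w=(1+u)^{1/4}-1.$$

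Note that $w^2\le u$. Our next proposition says that $w$ has finite energy and is, up to errors controlled by that energy, a supersolution of an equation in divergence form.

PROPOSITION 3. *There are functions $H$ and $S\ge0$ and a vector field $V$ such that*

$$\dot H\ge\operatorname{div}V-S,\qquad\|S(\cdot,\tau)\|^2\le Cn^{-4}\|f\|_{L^1},\tag{2.6}$$

*and, for every admissible interval $\mathcal I$,*

$$\int_{\mathcal I}\Big(\|\dot w\|^2+\varepsilon\|\nabla w\|^2+\|H-w\|^2+\varepsilon^{-1}\|V\|^2\Big)\,d\tau\le C\|f\|_{L^1}.\tag{2.7}$$

*Proof of Proposition* 3. Let $\alpha\in\{1/4,1/2\}$, $\Phi(u)=(1+u)^\alpha-1$ and $\chi=-\Phi''$. Then

$$\chi u\le\Phi'\le1,\qquad u|\chi'|\le2\chi,\qquad\Phi'^2\le u^{-1},\qquad\chi^2\le u^{-3}.$$

Define

$$Q=\dot u^2+\varepsilon|\nabla u|^2,\qquad H=\Phi+\Phi'\dot u-\chi Q,\qquad V=\varepsilon(\Phi'-2\chi\dot u)\nabla u+\Phi'E.$$

Equation (2.3) gives

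$$\partial_\tau(\Phi+\Phi'\dot u)=\operatorname{div}\big(\Phi'(\varepsilon\nabla u+E)\big)+\varepsilon\chi|\nabla u|^2+\chi\nabla u\cdot E-\chi\dot u^2,$$

$$\dot Q=2\varepsilon\operatorname{div}(\dot u\nabla u)-2\dot u^2+2\dot u\operatorname{div}E+\dot\varepsilon|\nabla u|^2.$$

Consequently

$$\dot H-\operatorname{div}V=\chi Q-\chi'\dot u\,(\dot u^2-\varepsilon|\nabla u|^2)-\dot\varepsilon\chi|\nabla u|^2+\chi\nabla u\cdot E-2\chi\dot u\operatorname{div}E.$$

By (2.2), the second term on the right is at most $\chi Q/5$ in absolute value. This is the reason for smoothing the ball averages. By (2.1) the third term is at most $2\chi Q/n$, and by (2.4) the last two together are at most $\chi Q/4+5\chi\tilde u^2$. Thus

$$\dot H\ge\operatorname{div}V+\tfrac12\chi Q-S,\qquad S=5\chi\tilde u^2.\tag{2.8}$$

Moreover $S\le5\tilde u^2/u$ and $S^2\le25\tilde u^4/u^3$.

First take $\alpha=1/2$. By (2.2) and (2.4) we have $|H|\le Cu+CS$, so $\int_X|H|\le C\|f\|_{L^1}$ for every $\tau$. Integrating (2.8) and using (2.5), we obtain

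$$\int_{\mathcal I}\int_X(1+u)^{-3/2}Q\,dx\,d\tau\le C\|f\|_{L^1}.$$

The integrand is $16(\dot w^2+\varepsilon|\nabla w|^2)$, so this bounds the first two terms of (2.7).

Now take $\alpha=1/4$, so that $\Phi=w$, and keep the corresponding $H,V,S$. Then (2.6) follows from (2.8) and (2.5). By (2.4),

$$\varepsilon\chi|\nabla u|^2\le\chi\sqrt\varepsilon|\nabla u|(2u+\tilde u)\le2\sqrt\varepsilon|\nabla w|+\tfrac12\varepsilon\chi|\nabla u|^2+\tfrac12\chi\tilde u^2.$$

It follows that

$$|H-w|\le2|\dot w|+4\sqrt\varepsilon|\nabla w|+S,\qquad|V|\le2\varepsilon|\nabla w|+\sqrt\varepsilon\,\tilde u/\sqrt u.$$

Together with (2.5), these inequalities bound the last two terms of (2.7). □

## 3. Proof of the logarithmic theorem

In this section we prove the following statement, which contains Theorem B.

THEOREM 4. *If $X=\mathbb R^n$ or $X$ has real rank one, then $c(X)\le C\log n$. In rank one, the weak type $(1,1)$ norm of $\mathcal M_{[1,\infty)}$ is at most $C$.*

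By (2.2), Chebyshev's inequality and homogeneity, for any set of radii $\mathcal R$ an estimate

$$\Big\|\sup_{r\in\mathcal R}w\Big\|^2\le K\|f\|_{L^1}\quad\text{for all }f\tag{3.1}$$

implies that the weak type $(1,1)$ norm of $\mathcal M_{\mathcal R}$ is at most $CK$.

The main range of radii is $n^{-2}\le r\le1$. Let $[t_0,t_1]$ be the corresponding range of $t$, and regard $w$ as a function of $t$. A *block* is an interval $B=[2^j,2^{j+1})$ that meets $[t_0,t_1]$. There are at most $CN$ blocks. For a dyadic interval $I$, let $\hat I$ be its dyadic parent. In particular $\hat B=[0,2^{j+1})$.

Choose the integer $L_0$ so that $2^{L_0}\le n/\sqrt N<2^{L_0+1}$. Let $\mathcal T$ consist of the intervals $\hat B$ and of the dyadic intervals $I\subseteq B$ with $|I|\ge2^{-L_0}|B|$, as $B$ ranges over the blocks. This is a tree of depth at most $CN$. Its *root* is its largest interval, and its *leaves* are the intervals $I\subset B$ with $|I|=2^{-L_0}|B|$. For $I=[a,a+s)\in\mathcal T$ define

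$$\bar w_I=\frac1s\int_{a+s}^{a+2s}w\,dt,\qquad w_I=P_s\bar w_I,\qquad I^*=[a+s,a+4s].$$

All the times that occur lie in $[t_0/2,8t_1]$, which corresponds to an admissible interval. On $I^*$ one has $\varepsilon\approx(a+s)/n$, and hence $s\ge c\sqrt N\varepsilon$. If $I$ is a leaf, then $s\approx\sqrt N\varepsilon$ on $I\cup I^*$. Finally, put

$$\mathcal D_s=(s\Lambda)^{1/4}P_s.$$

LEMMA 5. *For each $I\in\mathcal T$ other than the root there are $g_I,b_I\in L^2(X)$ such that*

$$w_I-w_{\hat I}\le\mathcal D_{|I|}\,g_I+b_I,\tag{3.2}$$

$$\sum_I\Big(\|g_I\|^2+\sqrt N\|b_I\|^2+|I|^2\|\Lambda w_I\|^2\Big)\le C\|f\|_{L^1}.\tag{3.3}$$

*Moreover $\|w_{\rm root}\|^2\le\|f\|_{L^1}$, and*

$$\Big\|\Big(\sup_{t_0\le t\le t_1}w-\max_{I\ {\rm leaf}}w_I\Big)_+\Big\|^2\le C\sqrt N\|f\|_{L^1}.\tag{3.4}$$

*Proof of Lemma* 5. Let $s=|I|$, and let $\zeta_I$ be the probability density in $t$ that defines $\bar w_I$. The function

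$$Z(t)=\int_0^t(\zeta_I-\zeta_{\hat I})$$

is supported in $I^*$ and satisfies $0\le Z\le1$. Integration by parts and (2.6) give

$$\int H(\zeta_I-\zeta_{\hat I})\,dt=-\int Z\,\partial_tH\,dt\le-\Lambda^{1/2}\int Z\phi\,dt+\int_{I^*}S\,d\tau,$$

where $\phi=\Lambda^{-1/2}\operatorname{div}(V/\varepsilon)$. Since $\|\phi\|\le\|V\|/\varepsilon$ and $dt=\varepsilon\,d\tau$, the estimate (2.7) gives

$$\int_{t_0/2}^{8t_1}\big(\|\Lambda^{1/2}w\|^2+\|\phi\|^2\big)\,dt\le C\|f\|_{L^1}.\tag{3.5}$$

Now $w_I-w_{\hat I}=(P_s-P_{2s})\bar w_I+P_{2s}(\bar w_I-\bar w_{\hat I})$, and $P_{2s}$ preserves inequalities. Therefore (3.2) holds with

$$g_I=(s\Lambda)^{-1/4}(1-P_s)\bar w_I-s^{-1/2}\mathcal D_s\int Z\phi\,dt,$$

$$b_I=P_{2s}\Big(\int(w-H)(\zeta_I-\zeta_{\hat I})\,dt+\int_{I^*}S\,d\tau\Big).$$

Let $\beta(x)=\min(x^{1/4},x^{-1/4})$. By the spectral theorem and the Cauchy–Schwarz inequality in $t$,

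$$\|g_I\|^2+s^2\|\Lambda w_I\|^2\le C\int_{I^*}\big(\|\beta(s\Lambda)\Lambda^{1/2}w\|^2+\|\beta(s\Lambda)\phi\|^2\big)\,dt.$$

Each $t$ belongs to at most four intervals $I^*$ with $|I|=s$, and $\sum_j\beta(2^jx)^2\le C$. So (3.5) bounds the first and third sums in (3.3). Next, by (2.6),

$$\|b_I\|^2\le C\int_{I^*}\frac\varepsilon s\,\|H-w\|^2\,d\tau+Cn^{-2}\Big(\frac s{a+s}\Big)^2\|f\|_{L^1}.$$

Since $\varepsilon/s\le C/\sqrt N$ on $I^*$, summation over the dyadic values of $s$ and (2.7) show that the first terms add up to at most $CN^{-1/2}\|f\|_{L^1}$. The second terms add up to at most $CNn^{-2}\|f\|_{L^1}$. This proves (3.3).

The bound for the root follows from $w^2\le u$. If $I$ is a leaf, then $I\cup I^*$ has length at most $C\sqrt N$ in the variable $\tau$. Hence

$$\Big\|\sup_{t\in I}|w-\bar w_I|\Big\|^2\le C\sqrt N\int_{I\cup I^*}\|\dot w\|^2\,d\tau.$$

Also

$$\|\bar w_I-w_I\|^2\le s\|\nabla\bar w_I\|^2\le\int_{I^*}\|\nabla w\|^2\,dt.$$

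The intervals $I\cup I^*$ attached to the leaves have bounded overlap, so (3.4) follows from (2.7). □

*Proof of Theorem* 4. Add the inequalities (3.2) along the path from a leaf to the root, which has at most $CN$ steps. The operators $\mathcal D_s$ are contractions on $L^2$, so the Cauchy–Schwarz inequality gives

$$\Big\|\max_{I\ {\rm leaf}}w_I\Big\|^2\le2\|w_{\rm root}\|^2+CN\sum_I\big(\|g_I\|^2+\|b_I\|^2\big)\le CN\|f\|_{L^1}.$$

With (3.4), this proves (3.1) for $\mathcal R=[n^{-2},1]$ and $K=CN$.

For $X=\mathbb R^n$ we use the localization theorem of Naor and Tao [9], which states in this case that

$$c(\mathbb R^n)\le C+C\sup_{r>0}\|\mathcal M_{[r,nr]}\|_{L^1\to L^{1,\infty}}.\tag{3.6}$$

By scaling, the supremum is at most the norm of $\mathcal M_{[n^{-2},1]}$. Thus $c(\mathbb R^n)\le CN$.

Suppose now that $X$ has rank one. For $r\ge1$ we have $\varepsilon\approx n^{-2}$. This range of radii is therefore admissible, and on it $\|w\|^2\le C\varepsilon\|\nabla w\|^2$ by Lemma 1. By (2.7),

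$$\Big\|\sup_{r\ge1}w\Big\|^2\le C\int_{\log v(1)}^\infty\big(\|w\|^2+\|\dot w\|^2\big)\,d\tau\le C\|f\|_{L^1}.$$

This proves the assertion about $\mathcal M_{[1,\infty)}$.

It remains to treat $r\le n^{-2}$. Fix $z\in X$, and let $f_z$ be the pullback under $\exp_z$ of the restriction of $f$ to $B(z,n^{-1}+n^{-2})$. The map $\exp_z^{-1}$ does not increase distances, and the Jacobian of $\exp_z$ lies between $1$ and $C$ on the ball of radius $2/n$. Hence

$$\mathcal M_{(0,n^{-2}]}f(\exp_z\xi)\le C\mathcal M_{\mathbb R^n}f_z(\xi)\qquad\text{for }|\xi|<n^{-1}.$$

It follows that

$$\big|\{\mathcal M_{(0,n^{-2}]}f>\lambda\}\cap B(z,n^{-1})\big|\le C\,c(\mathbb R^n)\,\lambda^{-1}\int_{B(z,n^{-1}+n^{-2})}f.$$

Integrate in $z$. Lemma 1 gives $v(n^{-1}+n^{-2})\le Cv(n^{-1})$, so the weak type norm of $\mathcal M_{(0,n^{-2}]}$ is at most $C\,c(\mathbb R^n)\le CN$. □

## 4. A maximal inequality for semiconvex functions

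In the rest of the paper $X=\mathbb R^n$. We write $|\nabla^2\phi|$ for the Hilbert–Schmidt norm of the Hessian. We will use the following estimates, whose constants are independent of $n$:

$$\Big\|\sup_{\sigma>0}P_\sigma|\phi|\Big\|_{L^p}\le C_p\|\phi\|_{L^p},\qquad\Big\|\Big(\int_0^\infty|\sigma\nabla^2P_\sigma\phi|^2\,\frac{d\sigma}\sigma\Big)^{1/2}\Big\|_{L^p}\le C_p\|\phi\|_{L^p},\qquad1<p<\infty.\tag{4.1}$$

The first estimate, and the second with $\Delta$ in place of $\nabla^2$, are Stein's theorems for symmetric diffusion semigroups [12]. To pass from $\Delta$ to $\nabla^2$, apply twice the dimension-free $L^p$ bound for the vector of Riesz transforms [13]. That bound extends to Hilbert space valued functions by Gaussian randomization.

The next proposition replaces the factor $N$, which came from the Cauchy–Schwarz inequality in Section 3, by $\sqrt N$.

PROPOSITION 6. *Consider the tree formed by a dyadic interval $R_0$ and its descendants down to some generation at most $N$. For each interval $I$ of the tree, let $w_I\in L^2(\mathbb R^n)$ be smooth and bounded, with bounded first and second derivatives. Let $g_I,b_I,\Omega_I\in L^2(\mathbb R^n)$, with $\Omega_I\ge0$ bounded. Suppose that (3.2) holds for $I\ne R_0$ and that*

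$$\nabla^2(w_I-w_R)\ge-|R|^{-1}\Omega_R\,{\rm Id}\qquad\text{whenever }I\subset R.\tag{4.2}$$

*Then*

$$\Big\|\max_{I\ {\rm leaf}}(w_I-w_{R_0})_+\Big\|^2\le C\sqrt N\sum_{I\ne R_0}\Big(\|g_I\|^2+\sqrt N\|b_I\|^2+\|\Omega_{\hat I}\|^2\Big).\tag{4.3}$$

*Proof of Proposition* 6. For an interval $R$ of the tree, let $Y_{R,L}$ be the maximum of $(w_I-w_R)_+$ over the descendants of $R$ of generation $L$. Let $\mathcal E_{R,L}$ be the part of the sum in (4.3) that comes from the descendants of generations $1,\dots,L$. Let $K(L)$ be the least constant such that

$$\|Y_{R,L'}\|^2\le K(L)\,\mathcal E_{R,L'}$$

for all $R$ and all $L'\le L$ for which these quantities are defined. By (3.2), $K(1)\le C$. We will show that

$$K(2L)\le\tfrac54K(L)+C\sqrt L.\tag{4.4}$$

Since $5/4<\sqrt2$, this gives $K(L)\le C\sqrt L$, and hence (4.3).

Fix $R$ and $L<L'\le2L$, and write $Y=Y_{R,L'}$ and $\mathcal E=\mathcal E_{R,L'}$. In what follows, $I$ ranges over the descendants of $R$ of generation $L$. Let $U_I$ be the maximum of $w_{I'}-w_R$ over the intervals $I'\subset I$ of generation $L'$. Put

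$$F_I=Y_{I,L'-L},\qquad c_I=w_I-w_R,\qquad c_*=\max_I(c_I)_+,\qquad|F|^2=\sum_IF_I^2.$$

Then $Y=\max_I(U_I)_+$ and $U_I\le F_I+c_I$. The definition of $K(L)$ gives

$$\int\big(c_*^2+|F|^2\big)\le K(L)\,\mathcal E.\tag{4.5}$$

*Step* 1. *A regularized maximum.* Let $\delta=1/20$. Define $y\ge0$ and $p_I\ge0$ by

$$p_I=\delta^{-1}(U_I-y)_+,\qquad\sum_Ip_I=y.$$

These equations have a unique solution, which is a continuous piecewise linear function of the vector $(U_I)$. So $y$ and the $p_I$ are Lipschitz functions on $\mathbb R^n$. With $|p|^2=\sum_Ip_I^2$, we have

$$y\le Y\le(1+\delta)y,\qquad|p|\le y.$$

Define

$$m_I=\frac{2y\,p_I^2}{|p|^2+\delta y^2}.$$

Here and below, quotients of this kind are set equal to $0$ where $y=0$. The functions $m_I$ are nonnegative and Lipschitz, and $\sum_Im_I\le2y$.

*Step* 2. *A pointwise inequality.* We claim that

$$y^2\le(1+\delta)\big(c_*^2+|F|^2\big)+\sum_Im_Ic_I.\tag{4.6}$$

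Assume $y>0$, and put $\vartheta=|p|^2/(|p|^2+\delta y^2)$. If $p_I>0$, then $y\le F_I+c_I$, and therefore

$$y^2\le F_I^2+2y(y-F_I)\le F_I^2+2yc_I.$$

Multiplying by $p_I^2/(|p|^2+\delta y^2)$ and summing, we get

$$\vartheta y^2\le\vartheta|F|^2+\sum_Im_Ic_I.$$

On the other hand, $y^2=\sum_Ip_Iy\le yc_*+|p||F|$, and so

$$y^2\le(1+|p|^2/y^2)\big(c_*^2+|F|^2\big).$$

Multiply this inequality by $1-\vartheta$, and note that $(1-\vartheta)|p|^2/y^2\le\delta$. Adding the two estimates gives (4.6).

Let $J$ range over the descendants of $R$ of generations $1,\dots,L$, and put $m_J=\sum_{I\subseteq J}m_I$. Since $m_I\ge0$, the inequalities (3.2) give

$$\sum_I\int m_Ic_I\le\sum_J\int m_J\big(\mathcal D_{|J|}g_J+b_J\big)\le\sqrt{\mathcal E}\,\big(\sqrt\Sigma+2L^{1/4}\|Y\|\big),\tag{4.7}$$

where

$$\Sigma=\sum_J\|\mathcal D_{|J|}m_J\|^2.$$

For the terms containing $b_J$ we used $\sum_J\|m_J\|^2\le4L\|Y\|^2$ and $L\le N$. The trivial bound for $\Sigma$ is $4L\|Y\|^2$. We will improve it by a factor $\sqrt L$.

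*Step* 3. *The use of convexity.* Define

$$\Theta=\tfrac12\big(y^2+\delta|p|^2\big),\qquad T=\Theta^{3/4},$$

so that $y^2/2\le\Theta\le y^2$. We claim that for each generation $j\le L$ and each $\sigma>0$,

$$\sum_{J\text{ of generation }j}|\nabla P_\sigma m_J|^2\le C\,P_\sigma(y^{1/2})\Big(|\nabla^2P_\sigma T|+|R|^{-1}P_\sigma(y^{1/2}\Omega_R)\Big).\tag{4.8}$$

Fix a unit vector $\omega$, and let primes denote derivatives in the direction $\omega$. Put

$$\mathcal N=(y')^2+\delta|p'|^2.$$

Where $p_I>0$ we have $U_I=y+\delta p_I$, and $p_I'=0$ almost everywhere on the set where $p_I=0$. Hence, almost everywhere,

$$\sum_Ip_IU_I'=yy'+\delta\,p\cdot p'=\Theta',\qquad\sum_Ip_I'U_I'=\mathcal N.$$

Each $U_I$ is a maximum of finitely many functions satisfying (4.2). So $U_I''\ge-\Omega_R/|R|$ in the sense of measures, and therefore

$$\Theta''\ge\mathcal N-y\,\Omega_R/|R|.$$

By the Cauchy–Schwarz inequality, $(\Theta')^2\le2\Theta\mathcal N$. Thus, for every constant $a>0$,

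$$\big((\Theta+a)^{3/4}\big)''\ge\tfrac34(\Theta+a)^{-1/4}\Big(\tfrac12\mathcal N-y\,\Omega_R/|R|\Big).$$

Apply $P_\sigma$ and let $a\to0$. We obtain

$$P_\sigma(y^{-1/2}\mathcal N)\le C\Big(|\nabla^2P_\sigma T|+|R|^{-1}P_\sigma(y^{1/2}\Omega_R)\Big),\tag{4.9}$$

and the right-hand side does not depend on $\omega$.

Next, differentiation of the formula for $m_I$ gives

$$|m_I'|\le C\big(y^{-2}p_I^2\sqrt{\mathcal N}+y^{-1}p_I|p_I'|\big).$$

If $|p|_J^2=\sum_{I\subseteq J}p_I^2$, it follows that $|m_J'|\le Cy^{-1}|p|_J\sqrt{\mathcal N}$. By the Cauchy–Schwarz inequality,

$$|\partial_\omega P_\sigma m_J|^2\le C\,P_\sigma\big(y^{-3/2}|p|_J^2\big)\,P_\sigma\big(y^{-1/2}\mathcal N\big).$$

Use (4.9), take the supremum over $\omega$, and sum over the intervals $J$ of generation $j$. Since $\sum_J|p|_J^2\le y^2$, this proves (4.8).

*Step* 4. *Final estimates.* For $x>0$ one has

$$x^{1/2}e^{-2x}\le C\int_{1/2}^\infty\sigma^{-1/2}xe^{-2\sigma x}\,d\sigma.$$

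By the spectral theorem,

$$\|\mathcal D_sm\|^2\le C\int_{s/2}^\infty(s/\sigma)^{1/2}\,\|\nabla P_\sigma m\|^2\,d\sigma.$$

Apply this with $s=|J|$ and $m=m_J$, and sum over $J$. For fixed $\sigma$, the factors $(s/\sigma)^{1/2}$ with $s=2^{-j}|R|\le2\sigma$ add up to at most $C\min\big(1,(|R|/\sigma)^{1/2}\big)$.

For $\sigma\ge|R|$ we use the bound $\sum_J\|\nabla P_\sigma m_J\|^2\le C\|y\|^2/\sigma$ in each generation. These values of $\sigma$ contribute at most $C\|y\|^2$ to $\Sigma$. For $2^{-L-1}|R|\le\sigma\le|R|$ we use (4.8). With $y^*=\sup_\sigma P_\sigma(y^{1/2})$, the Cauchy–Schwarz inequality in $\sigma$ gives

$$\Sigma\le C\|y\|^2+C\sqrt L\int y^*\Big(\int_0^\infty|\sigma\nabla^2P_\sigma T|^2\,\frac{d\sigma}\sigma\Big)^{1/2}dx+C\int y^*\,y^{1/2}\,\Omega_R\,dx.$$

Now $\|y^{1/2}\|_{L^4}=\|y\|^{1/2}$ and $\|T\|_{L^{4/3}}\le\|y\|^{3/2}$. Hölder's inequality and (4.1), with $p=4$ and $p=4/3$, give

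$$\Sigma\le C\sqrt L\,\|y\|^2+C\|y\|\,\|\Omega_R\|\le C\sqrt L\,\big(\|Y\|^2+\mathcal E\big).$$

Combining this with (4.5), (4.6) and (4.7), we find

$$\|Y\|^2\le(1+\delta)^3K(L)\mathcal E+CL^{1/4}\sqrt{\mathcal E}\,\big(\|Y\|+\sqrt{\mathcal E}\big)\le(1+\delta)^3K(L)\mathcal E+\delta\|Y\|^2+C\sqrt L\,\mathcal E.$$

Since $(1+\delta)^3/(1-\delta)<5/4$, this proves (4.4). □

## 5. Proof of the Euclidean theorem

We first check that $w$ is semiconvex.

LEMMA 7. *Let $\Omega=\min\big(\mathcal Mf,(\mathcal Mf)^{1/4}\big)$. Then $\nabla^2w\ge-Ct^{-1}\Omega\,{\rm Id}$, and $\|\Omega\|^2\le CN\|f\|_{L^1}$.*

*Proof of Lemma* 7. In $\mathbb R^n$ one has $\eta=n\log(\rho/r)$ and $\log k=-\tau-\eta+\log\psi(\eta)$. Let primes denote derivatives in the direction of a unit vector. Since $\eta''\le n/\rho^2$, the bounds on $\psi$ give

$$(\log k)''\ge-\tfrac1{100}(\eta')^2-\frac{2n}{\rho^2},\qquad|(\log k)'|\ge\tfrac9{10}|\eta'|.$$

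Hence

$$k''\ge\frac34\,\frac{(k')^2}k-\frac{2n}{\rho^2}\,k.$$

We have $(u')^2\le u\cdot f*\big((k')^2/k\big)$ and $2n/\rho^2=t^{-1}e^{-2\eta/n}$. Therefore

$$w''=\tfrac14(1+u)^{-3/4}\Big(u''-\frac34\,\frac{(u')^2}{1+u}\Big)\ge-t^{-1}(1+u)^{-3/4}\,f*\big(e^{2|\eta|/n}k\big).$$

The kernel $e^{24|\eta|/n}k$ is at most $Ce^{-|\eta|/20}/v(\rho)$, which is radially decreasing and has integral at most $C$. Thus $u\le C\mathcal Mf$, and Hölder's inequality gives

$$f*\big(e^{2|\eta|/n}k\big)\le Cu^{11/12}(\mathcal Mf)^{1/12}.$$

Since $(1+u)^{-3/4}u^{11/12}\le\min(u^{11/12},u^{1/6})$, the first assertion follows. The second follows by integrating the distribution function of $\mathcal Mf$, which is at most $CN\lambda^{-1}\|f\|_{L^1}$ by Theorem 4. □

*Proof of Theorem* A. We use the tree $\mathcal T$ and the functions of Lemma 5. In view of (3.1), (3.4) and (3.6), it suffices to prove that

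$$\Big\|\max_{I\ {\rm leaf}}w_I\Big\|^2\le C\sqrt N\|f\|_{L^1}.\tag{5.1}$$

Let $L_1=\lceil2\log_2N\rceil$, which is less than $L_0$. If a leaf $I$ lies in the block $B$, let $R_0\supset I$ be the descendant of $B$ of generation $L_1$, and write

$$w_I=(w_I-w_{R_0})+(w_{R_0}-w_{\hat B})+w_{\hat B}.\tag{5.2}$$

We bound the three terms from above separately.

For the first term, put $\Omega^*=\sup_\sigma P_\sigma\Omega$. This function is bounded, and $\|\Omega^*\|^2\le CN\|f\|_{L^1}$ by (4.1) and Lemma 7. If $I\subseteq B$, then $w_I$ is an average of the functions $P_{|I|}w(\cdot,t)$ with $t\ge|B|$. So $\nabla^2w_I\ge-C|B|^{-1}\Omega^*\,{\rm Id}$, and (4.2) holds for $R\subseteq B$ with

$$\Omega_R=|R|\,|\nabla^2w_R|+C\frac{|R|}{|B|}\,\Omega^*.$$

Within each block, the numbers $(|R|/|B|)^2$ over all generations at least $L_1$ add up to at most $2N^{-2}$. There are at most $CN$ blocks, and $\|\nabla^2w_R\|=\|\Lambda w_R\|$. By (3.3), the sum of $\|\Omega_R\|^2$ over all these intervals $R$ is at most $C\|f\|_{L^1}$. Apply Proposition 6 below each $R_0$ and add the results. By (3.3) again,

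$$\Big\|\max_{I\ {\rm leaf}}(w_I-w_{R_0})_+\Big\|^2\le C\sqrt N\|f\|_{L^1}.$$

The second term in (5.2) is a sum of $L_1+1$ increments. By (3.2), (3.3) and the Cauchy–Schwarz inequality,

$$\Big\|\max_{R_0}(w_{R_0}-w_{\hat B})_+\Big\|^2\le C\log N\,\|f\|_{L^1}.$$

For the third term, the intervals $\hat B$ form a single chain $I_1\subset I_2\subset\dots\subset I_M$, where $M\le CN$ and $I_M$ is the root. Put $a_i=\mathcal D_{|I_i|}g_{I_i}$. Then

$$w_{I_j}\le w_{\rm root}+\sum_{j\le i<M}a_i+\sum_{i<M}|b_{I_i}|.$$

By (3.3), the last sum has squared norm at most $C\sqrt N\|f\|_{L^1}$. The lengths $|I_i|$ are distinct powers of $2$, so the spectral theorem gives

$$\Big\|\sum_{i\in\mathcal J}a_i\Big\|^2\le C\sum_{i\in\mathcal J}\|g_{I_i}\|^2$$

for every set of indices $\mathcal J$. Split each partial sum into at most $C\log M$ dyadic ranges of indices, as in the Rademacher–Menshov inequality. This gives

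$$\Big\|\max_j\Big|\sum_{j\le i<M}a_i\Big|\Big\|^2\le C(\log N)^2\|f\|_{L^1}.$$

Since $\|w_{\rm root}\|^2\le\|f\|_{L^1}$ and $(\log N)^2\le C\sqrt N$, the three estimates together prove (5.1), and with it Theorem A. □

## References

[1] J. M. Aldaz, The weak type (1,1) bounds for the maximal function associated to cubes grow to infinity with the dimension, *Ann. of Math.* **173** (2011), 1013–1023.

[2] L. Boccardo and T. Gallouët, Non-linear elliptic and parabolic equations involving measure data, *J. Funct. Anal.* **87** (1989), 149–169.

[3] S. Chatterjee, *Superconcentration and Related Topics*, Springer, 2014.

[4] R. Eldan and J. R. Lee, Regularization under diffusion and anticoncentration of the information content, *Duke Math. J.* **167** (2018), 969–993.

[5] A. S. Iakovlev and J.-O. Strömberg, Lower bounds for the weak type (1,1) estimate for the maximal function associated to cubes in high dimensions, *Math. Res. Lett.* **20** (2013), 907–918.

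[6] A. D. Ionescu, An endpoint estimate for the Kunze-Stein phenomenon and related maximal operators, *Ann. of Math.* **152** (2000), 259–275.

[7] H.-Q. Li and N. Lohoué, Fonction maximale centrée de Hardy–Littlewood sur les espaces hyperboliques, *Ark. Mat.* **50** (2012), 359–378.

[8] A. Matsumura, On the asymptotic behavior of solutions of semi-linear wave equations, *Publ. Res. Inst. Math. Sci.* **12** (1976), 169–189.

[9] A. Naor and T. Tao, Random martingales and localization of maximal inequalities, *J. Funct. Anal.* **259** (2010), 731–779.

[10] M. Pierre, Parabolic capacity and Sobolev spaces, *SIAM J. Math. Anal.* **14** (1983), 522–533.

[11] D. Spector and C. B. Stockdale, The weak-type (1,1) bound for the Hardy–Littlewood maximal function is $O(\sqrt n\log n)$, preprint (2026), arXiv:2609.05377.

[12] E. M. Stein, *Topics in Harmonic Analysis Related to the Littlewood-Paley Theory*, Ann. of Math. Studies **63**, Princeton Univ. Press, 1970.

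[13] E. M. Stein, Some results in harmonic analysis in $\mathbb R^n$, for $n\to\infty$, *Bull. Amer. Math. Soc.* **9** (1983), 71–73.

[14] E. M. Stein, Problems in harmonic analysis related to curvature and oscillatory integrals, *Proc. Internat. Congress of Mathematicians* (Berkeley, 1986), Amer. Math. Soc., 1987, 196–221.

[15] E. M. Stein and J.-O. Strömberg, Behavior of maximal functions in $\mathbb R^n$ for large $n$, *Ark. Mat.* **21** (1983), 259–269.

[16] J.-O. Strömberg, Weak type $L^1$ estimates for maximal functions on non-compact symmetric spaces, *Ann. of Math.* **114** (1981), 115–126.
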